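\documentclass[10pt]{amsart}
\usepackage{amssymb}
\title{Every long cycle computes the critical height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\hcrit}{\hat{h}_{\mathrm{crit}}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\begin{abstract}
Let $f$ be a rational function of degree $d\geq 2$ over a number field. We prove that the height of the multiplier of a cycle, divided by the period, converges along every sequence of distinct cycles. The limit is the critical height up to a bounded correction, and any infinite set of cycles determines the Lyapunov exponent of $f$ at every place. We also prove a uniform version: away from the Latt\`es maps, the multipliers of any $2d-1$ long cycles of comparable periods define a moduli height.
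\end{abstract}
\maketitle

Let $f\in\overline{\QQ}(z)$ have degree $d\geq 2$ and canonical height $\hat h_f$. Silverman's \emph{critical height} \cite{barbados} is
\[\hcrit(f)=\sum_c\hat h_f(c),\]
where sums over $c$ always run over the $2d-2$ critical points, repeated according to multiplicity. It vanishes exactly when $f$ is post-critically finite (PCF). Fix an ample Weil height $h_{\M_d}\geq 1$ on the moduli space $\M_d$. Ingram \cite[Theorem~1]{ingram} proved Silverman's conjecture that
\begin{equation}\label{eq:ingram}
c_1h_{\M_d}(f)-c_2\leq\hcrit(f)\leq c_3h_{\M_d}(f)+c_4
\end{equation}
for all non-Latt\`es $f$, with positive constants independent of $f$.

The link between the two sides of \eqref{eq:ingram} is supplied by multipliers of periodic cycles. Gauthier, Okuyama and Vigny \cite{gov} made this link quantitative, approximating $\hcrit(f)$ by the normalized height of the collection of all multipliers of a large period $n$. That is an average over about $d^n/n$ cycles, and it leaves open how any one of them behaves. Over $\CC$ a single cycle can be very atypical: it may linger near a fixed point, or pass very close to a critical point. Our main result is that, from the arithmetic point of view, there are no atypical long cycles.

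Suppose that $f$ is defined over a number field $K$. For $v\in M_K$, let $|\cdot|_v$ extend a standard absolute value of $\QQ$, and put $w_v=[K_v:\QQ_v]/[K:\QQ]$. Let $\mu_v$ be the equilibrium measure of $f$ on the Berkovich projective line over $\CC_v$, let $f^\#$ be the chordal derivative, and let
\[L_v(f)=\int\log f^\#\,d\mu_v\]
be the Lyapunov exponent. Writing $t^+=\max\{t,0\}$, we set
\[\Lambda(f)=\sum_{v\in M_K}w_vL_v(f)^+.\]
This is the critical height, corrected at the primes $p\leq d$. Indeed, as we recall in Section~\ref{sec:global},
\begin{equation}\label{eq:Lambda}
\hcrit(f)=\sum_{v\in M_K}w_vL_v(f)\quad\text{and}\quad 0\leq\Lambda(f)-\hcrit(f)\leq\log\operatorname{lcm}(1,\dots,d).
\end{equation}
By the period of a cycle we always mean its exact period.

\begin{theorem}\label{th:main}
Let $f\in K(z)$ have degree at least $2$, and let $\lambda$ be the multiplier of an arbitrary cycle of $f$ of period $n$. Then, as $n\to\infty$,
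\begin{equation}\label{eq:mainheight}
\frac{h(\lambda)}{n}\longrightarrow\Lambda(f).
\end{equation}
Moreover, for each $v\in M_K$,
\begin{equation}\label{eq:mainlocal}
\frac{1}{[K(\lambda):K]}\sum_{\sigma}\left|\frac1n\log|\sigma(\lambda)|_v-L_v(f)\right|\longrightarrow 0,
\end{equation}
where $\sigma$ runs over the $K$-embeddings of $K(\lambda)$ into $\CC_v$.
\end{theorem}

No cycles are excluded, and no assumption is made about the critical orbits. By the product formula and \eqref{eq:Lambda}, the theorem recovers the critical height exactly. If $S\subseteq M_K$ is finite and contains every place with $L_v(f)\neq0$, then along any sequence of distinct cycles
\[\hcrit(f)=\lim\frac{-1}{n[K(\lambda):K]}\sum_{v\notin S}w_v\log|N_{K(\lambda)/K}(\lambda)|_v.\]
Huguin \cite{huguin} and Ji, Xie and Zhang \cite{jxzspan} have used equidistribution to study the conjugates of multipliers of suitably chosen cycles. For an arbitrary cycle, equidistribution bounds the average of $\frac1n\log|\sigma(\lambda)|_v$ only from above, since $\log f^\#$ is singular at the critical points. The substance of Theorem~\ref{th:main} is the lower bound.

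Our second result is uniform over moduli space. It is an analogue for heights of the Fatou--Shishikura inequality, which allows at most $2d-2$ non-repelling cycles.

\begin{theorem}\label{th:uniform}
There is a constant $C$, depending only on $d$ and the choice of $h_{\M_d}$, such that the following hold for every $f\in\M_d(\overline\QQ)$. If $\lambda$ is the multiplier of a cycle of period $n$, then
\begin{equation}\label{eq:upper}
\frac{h(\lambda)}{n}\leq\Lambda(f)+C\,\frac{(\log 2n)^{3/2}}{\sqrt n}\,h_{\M_d}(f).
\end{equation}
If $\lambda_1,\dots,\lambda_m$ are the multipliers of distinct cycles of periods $n_1,\dots,n_m$, and $D=n_1+\cdots+n_m$, then
\begin{equation}\label{eq:lower}
\sum_{i=1}^m\frac{h(\lambda_i)}{n_i}\geq\big(m-(2d-2)\big)\Lambda(f)-C\sqrt D\,(\log 2D)^{3/2}\Big(\sum_{i=1}^m\frac1{n_i}\Big)h_{\M_d}(f).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:moduli}
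For each $d\geq2$ there are positive constants $n_0,c_5,c_6,c_7$ with the following property. If $f\in\M_d(\overline\QQ)$ is not a Latt\`es map and $n\geq n_0$, then any $2d-1$ distinct cycles of $f$ with periods $n_i\in[n,n^{3/2}]$ have multipliers satisfying
\[c_5h_{\M_d}(f)-c_6\leq\sum_{i=1}^{2d-1}\frac{h(\lambda_i)}{n_i}\leq c_7h_{\M_d}(f).\]
\end{corollary}

The constants depend neither on the periods nor on the choice of cycles. Since $\dim\M_d=2d-2$, the statement is false for $2d-3$ cycles. We do not know whether it holds for $2d-2$.

Theorem~\ref{th:main} comes from an equidistribution theorem for test functions with a logarithmic singularity. Szpiro and Tucker \cite{st} used Roth's theorem to prove such a result for the set of all points of period dividing $n$, and suggested that it might persist for Galois orbits. It fails for general points of small height \cite{autissier,bir}. It would imply Ih's conjecture that only finitely many preperiodic points are $S$-integral relative to a given non-preperiodic point. That conjecture is known for power maps and Latt\`es maps \cite{bir}, and for points lying in the Fatou set at every place \cite{petsche}. We obtain the following case, in which the singularity may lie in the Julia set. Here $[x,y]_v$ denotes chordal distance.

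\begin{theorem}\label{th:log}
Let $f\in K(z)$ have degree at least $2$, and suppose that $f^k(\alpha)$ is a critical point for some $k\geq0$. Fix $v\in M_K$ and an embedding $\overline K\to\CC_v$ over $K$. If $\Omega$ is the union of the $K$-conjugates of an arbitrary cycle of period $n$, then as $n\to\infty$,
\[\frac1{\#\Omega}\sum_{x\in \Omega}\log[x,\alpha]_v\longrightarrow\int\log[x,\alpha]_v\,d\mu_v(x).\]
If $\alpha$ is not preperiodic and $S\subseteq M_K$ is finite, then only finitely many cycles consist of points that are $S$-integral relative to $\alpha$.
\end{theorem}

This is not the whole of Ih's conjecture, since $\alpha$ must land on a critical point and integrality is required of an entire cycle.

We now outline the proofs. At each place, $\log|\lambda|_v$ differs from $nL_v(f)$ by a sum of Green's functions between the cycle and the critical points. A standard energy estimate controls this sum, except for the terms coming from points very near a critical point $c$. If two periodic points are both near $c$, then $f$ brings them much closer together, and they need many iterates to separate again. This costs an amount of energy that is quadratic in their logarithmic proximity to $c$, while the product formula limits the energy available. So in any finite union of cycles, only \emph{one} point can have a large effect for each $c$ and $v$. This gives Theorem~\ref{th:uniform}. For a fixed $f$, the one remaining point contributes $O(n)$, since otherwise its cycle attracts $c$. That is negligible provided that the number of Galois conjugates of the cycle tends to infinity. We prove this for non-PCF maps, using the fact that the stabilizer of a cycle acts on it through an abelian group. This last step gives no rate of convergence.

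Finally, Theorem~\ref{th:main} has consequences for rigidity. Two polynomials are \emph{intertwined} if they act coordinatewise so as to preserve a curve in $\mathbb A^2$ that surjects onto both axes.

\begin{corollary}\label{cor:common}
Let $f_1,f_2\in K(z)$ have degrees at least $2$. If infinitely many numbers are multipliers of both, then there is a $\theta>0$ with $L_v(f_1)=\theta L_v(f_2)$ for all $v\in M_K$. Suppose further that, for infinitely many $n$, some cycle of $f_1$ and some cycle of $f_2$ of period $n$ have the same multiplier. Then $\theta=1$, and the following hold.
\begin{enumerate}
\item[(a)] We have $\hcrit(f_1)=\hcrit(f_2)$. In particular, given $f_1$, the non-Latt\`es $f_2\in\M_d(\overline\QQ)$ with this property form a set of bounded height.
\item[(b)] If $K\subseteq\CC$, if $f_1$ and $f_2$ are polynomials of the same degree, and if the Julia set of $f_1$ is disconnected, then $f_1$ is intertwined with $f_2$ or with its complex conjugate.
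\end{enumerate}
\end{corollary}

Part (b) combines Theorem~\ref{th:main} with a theorem of Ji, Xie and Zhang \cite{jxz} on Lyapunov exponents. The new feature is that an arbitrarily sparse infinite set of multipliers suffices, in place of the full multiplier spectrum.

Section~\ref{sec:local} contains the local estimates, and Section~\ref{sec:global} deduces Theorem~\ref{th:uniform} and Corollary~\ref{cor:moduli} from them. In Section~\ref{sec:galois} we count the conjugates of a cycle. The results about a fixed map are proved in Section~\ref{sec:fixed}.

\section{Cycles near critical points}\label{sec:local}

Throughout this section $K$ is $\CC$ or $\CC_p$, and $f\in K(z)$ has degree $d\geq2$. The constants $A_0,A_1,A_2$, and all implied constants, depend only on $d$.

Give $K^2$ the Euclidean norm if $K=\CC$, and the maximum norm otherwise. For $x,y\in\PP^1(K)$ with lifts $\mathbf x,\mathbf y\in K^2$ of norm $1$, set
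\[[x,y]=|\mathbf x\wedge\mathbf y|\leq1\quad\text{and}\quad\ell(x,y)=-\log[x,y].\]
Let $F$ be a homogeneous lift of $f$, let $\|F\|$ be the largest absolute value of its coefficients, and put
\begin{equation}\label{eq:R}
R=2d\log\|F\|-\log|\Res(F)|+\log^+|2(2d)!|.
\end{equation}
This does not depend on the lift, so we take $\|F\|=1$. We have $R\geq\log^+|2|$. Hence an additive error that depends only on $d$, and occurs only when $K=\CC$, is $O(R)$.

Put $\psi(x)=\log\|F(\mathbf x)\|$. The usual resultant estimate \cite[\S1]{ingram} gives $\psi=O(R)$. Define
\[u(x)=\sum_{j\geq0}\frac{\psi(f^j(x))}{d^{j+1}}-\frac{\log|\Res(F)|}{2d(d-1)}=O(R).\]
The Arakelov--Green's function of $f$ is then
\[g(x,y)=\ell(x,y)+u(x)+u(y).\]
These functions extend to the Berkovich line, where $u$ is continuous. If $\mu$ is the equilibrium measure, then by \cite[\S10.2]{br},
\begin{equation}\label{eq:green}
\int g(x,y)\,d\mu(x)=0\quad\text{and}\quad g(f(x),y)=\sum_{f(\beta)=y}g(x,\beta),
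\end{equation}
with preimages counted with multiplicity. We write $L=\int\log f^\#d\mu$.

We can factor $F(\mathbf x)\wedge F(\mathbf y)=(\mathbf x\wedge\mathbf y)B(\mathbf x,\mathbf y)$, where $B$ has bidegree $(d-1,d-1)$ and its coefficients are fixed integer polynomials in those of $F$. For lifts of norm $1$,
\begin{equation}\label{eq:B}
[f(x),f(y)]=[x,y]\,|B(\mathbf x,\mathbf y)|\,e^{-\psi(x)-\psi(y)}\quad\text{and}\quad f^\#(x)=|B(\mathbf x,\mathbf x)|\,e^{-2\psi(x)}.
\end{equation}
The form $B(\mathbf x,\mathbf x)$ has degree $2d-2$ and cuts out the critical divisor. We will also use that, given $\mathbf x$, the lift $\mathbf y$ can be chosen with
\begin{equation}\label{eq:lifts}
\|\mathbf x-\mathbf y\|\leq\max\{1,|2|\}[x,y].
\end{equation}

The second assertion of our first lemma is an observation of Przytycki \cite{przytycki}.

\begin{lemma}\label{lem:contract}
There is an $A_0>0$ such that for every critical point $c$ and all $x,y\in\PP^1(K)$,
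\begin{equation}\label{eq:contract}
\ell(f(x),f(y))\geq\ell(x,y)+\min\{\ell(x,c),\ell(y,c)\}-A_0R\geq\ell(x,y)-A_0R.
\end{equation}
If $x$ has period $n$ and $\ell(x,c)>(A_0+1)Rn$, then $f^{kn}(c)\to x$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Choose lifts of $x$ and $y$ close to a lift $\mathbf c$ of $c$, as in \eqref{eq:lifts}. Since $B(\mathbf c,\mathbf c)=0$, we have $|B(\mathbf x,\mathbf y)|\leq e^{O(R)}\max\{[x,c],[y,c]\}$. Now \eqref{eq:contract} follows from \eqref{eq:B}.

For the second assertion we may assume $x\neq c$. Put $\delta=\ell(x,c)-(A_0+1)Rn>0$. If $\ell(x,y)\geq\ell(x,c)$, then $\ell(y,c)\geq\ell(x,c)-R$ by the triangle inequality. Using the first bound in \eqref{eq:contract} once and the second $n-1$ times, we get $\ell(x,f^n(y))\geq\ell(x,y)+\delta$. Apply this repeatedly, starting from $y=c$.
\end{proof}

The next lemma is known. The formula is due to DeMarco \cite{demarco} and Okuyama \cite{okuyama}, and for lower bounds on $L$ see \cite{jacobs,frl2}. We include the short proof.

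\begin{lemma}\label{lem:formula}
If $X$ is a cycle of period $n$ and multiplier $\lambda$, then
\begin{equation}\label{eq:formula}
\log|\lambda|=nL-\sum_c\sum_{x\in X}g(x,c),
\end{equation}
where both sides are $-\infty$ if $\lambda=0$. We have $L\leq A_0R$. Also $L\geq\frac12\log d$ if $K=\CC$, and $L\geq\log\kappa$ if $K=\CC_p$, where $\kappa=\min_{1\leq j\leq d}|j|$.
\end{lemma}

\begin{proof}
The functions $\log|B(\mathbf x,\mathbf x)|+\sum_c\ell(x,c)$ and $\psi-du+u\circ f$ are constant. So \eqref{eq:B} gives
\begin{equation}\label{eq:cocycle}
\log f^\#(x)=L'-\sum_cg(x,c)+2u(f(x))-2u(x)
\end{equation}
for a constant $L'$, and this extends to the Berkovich line by continuity. Integrating against the invariant measure $\mu$ shows that $L'=L$. Summing over $X$ gives \eqref{eq:formula}. The upper bound on $L$ follows from $f^\#\leq e^{A_0R}$, and the lower bound over $\CC$ is classical \cite{flm,lyubich}.

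Let $K=\CC_p$, and let $\zeta$ be a point of type~II, of chordal diameter $r$. All but finitely many of the open disks of radius $r$ attached to $\zeta$ are mapped by $f$ onto open disks of radius $\diam f(\zeta)$. Choose one, and let $j\leq d$ be the degree of $f$ on it. After isometric changes of coordinate in source and target, we have $f(z)=\sum_{i\geq1}a_iz^i$ for $|z|<r$, with $\diam f(\zeta)=|a_j|r^j$. Hence
\[f^\#(\zeta)\geq|ja_j|r^{j-1}\geq\kappa\,\frac{\diam f(\zeta)}{\diam\zeta}.\]
It follows that $(f^N)^\#\geq\kappa^N$ on $f^{-N}(\zeta_0)$, where $\zeta_0$ is the Gauss point. Put $\nu_k=d^{-k}(f^k)^*\delta_{\zeta_0}$. By \eqref{eq:green},
\[\int g(x,c)\,d\nu_k(x)=d^{-k}g(\zeta_0,f^k(c))=O(Rd^{-k}).\]
Sum \eqref{eq:cocycle} along $N$ steps of an orbit and integrate against $\nu_N$. This gives $N\log\kappa\leq NL+O(R)$, and we let $N\to\infty$.
\end{proof}

We next smooth the Green's function, following Favre and Rivera-Letelier \cite{frl}. The scale of smoothing depends on $R$, so that the errors can later be summed over all places.

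\begin{lemma}\label{lem:smooth}
There is an $A_1>0$ such that the following holds for every integer $D\geq1$. The number $s_0=A_1R\log2D$ is at least $(A_0+3)R$. For each $s\geq s_0$ there is a real symmetric positive semidefinite kernel $g_s$ on $\PP^1(K)$ with $|g_s|\leq s+O(R)$ and
\begin{equation}\label{eq:smooth}
(\ell-s)^+-O(R/D)\leq g-g_s\leq(\ell-s+2R)^++O(R/D).
\end{equation}
\end{lemma}

\begin{proof}
Put $\epsilon=e^{-s}$. We first claim that, for $A_1$ large,
\begin{equation}\label{eq:holder}
u(x)-u(y)=O(R/D)\quad\text{whenever }[x,y]\leq\epsilon.
\end{equation}
If $R=0$ then $u=0$, so assume $R>0$. Let $J=\lceil\log_22D\rceil$. The terms with $j\geq J$ in the series for $u$ total $O(R/D)$. For $j<J$, by \eqref{eq:lifts} and \eqref{eq:contract}, the points $f^j(x)$ and $f^j(y)$ have lifts $\mathbf x_j,\mathbf y_j$ of norm $1$ with
\[\frac{\|F(\mathbf x_j)-F(\mathbf y_j)\|}{\|F(\mathbf x_j)\|}\leq e^{O(R)+A_0RJ-s}\leq(2D)^{-2R}<1.\]
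If $K=\CC_p$, this gives $\psi(f^j(x))=\psi(f^j(y))$. If $K=\CC$, then $2R>1$, and the two values differ by $O(1/D)$. This proves \eqref{eq:holder}. Increasing $A_1$, we may assume that $s_0\geq(A_0+3)R$, and that $\epsilon\leq1/(2D)$ when $K=\CC$.

If $K=\CC$, let $\omega_x$ be the uniform probability measure on the circle of chordal radius $\epsilon$ about $x$. If $K=\CC_p$, let $\omega_x$ be the Dirac mass at the point of diameter $\epsilon$ on the segment from $x$ to the Gauss point. Define
\[g_s(x,y)=\iint g\,d\omega_x\,d\omega_y\quad\text{and}\quad\ell_s(x,y)=\iint\ell\,d\omega_x\,d\omega_y.\]
For real numbers $a_i$, it follows from \eqref{eq:green} that $\sum a_ia_jg_s(x_i,x_j)$ is the energy of $\sum a_i(\omega_{x_i}-\mu)$. This measure has total mass zero and continuous potential, so its energy is non-negative \cite[Propositions~2.6 and~4.5]{frl}. Thus $g_s$ is positive semidefinite.

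By \eqref{eq:holder} and the continuity of $u$, we have $g_s(x,y)=\ell_s(x,y)+u(x)+u(y)+O(R/D)$. So it remains to show that
\begin{equation}\label{eq:ells}
\min\{\ell,s-2R\}-O(R/D)\leq\ell_s\leq\min\{\ell,s\}+O(R/D).
\end{equation}
If $K=\CC_p$, then $\ell_s=\min\{\ell,s\}$. Let $K=\CC$, and write $\rho=[x,y]$. Rotating $x$ to $0$ and applying Jensen's formula, we find
\begin{align*}
\int\ell(x',y)\,d\omega_x(x')&=-\log\max\left\{\rho\sqrt{1-\epsilon^2},\ \epsilon\sqrt{1-\rho^2}\right\}\\
&=\min\{\ell(x,y),s\}+O(\epsilon^2).
\end{align*}
Hence $\ell_s(x,y)=\int\min\{\ell(x,y'),s\}\,d\omega_y(y')+O(\epsilon^2)$. Replacing the minimum by $\ell(x,y')$ and using the same formula gives the upper bound in \eqref{eq:ells}. If $\rho\geq2\epsilon$, this replacement changes nothing, and the lower bound follows as well. If $\rho<2\epsilon$, the integrand is at least $s-\log3\geq s-2R$.
\end{proof}

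For the rest of the section, let $\Omega\subseteq\PP^1(K)$ be a non-empty finite union of cycles, let $D=\#\Omega$, and take $s_0$ as in Lemma~\ref{lem:smooth}. For $Z\subseteq \Omega$, put
\[\E(Z)=\sum_{\substack{x,y\in Z\\x\neq y}}g(x,y)+A_2RD\log2D.\]
Sum the lower bound in \eqref{eq:smooth} over pairs $x\neq y$, and use $g_s(x,x)\leq s+O(R)$. This shows that $A_2$ can be chosen so that, for $s\in\{s_0,2s_0\}$,
\begin{equation}\label{eq:energy}
\sum_{x,y\in Z}g_s(x,y)+\sum_{\substack{x,y\in Z\\x\neq y}}(\ell(x,y)-s)^++R\leq\E(Z).
\end{equation}
All three terms on the left are non-negative. Our error term will be
\[\Delta(Z)=(\log2D)\sqrt{R\,\big(\E(\Omega)+\E(Z)\big)},\]
which is at least $R\log 2D$. The following lemma is the main local estimate.

\begin{lemma}\label{lem:key}
Let $Z\subseteq \Omega$.
\begin{enumerate}
\item[(a)] For every $\alpha\in\PP^1(K)$, we have $\sum_{x\in Z}g(x,\alpha)\geq-O(\Delta(Z))$.
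\item[(b)] Let $c$ be a critical point, and let $x_c$ be a point of $\Omega$ at minimal chordal distance from $c$. Then
\[\Big|\sum_{x\in Z\setminus\{x_c\}}g(x,c)\Big|\ll\Delta(Z).\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality for the kernel $g_{2s_0}$, and by \eqref{eq:energy},
\begin{equation}\label{eq:cs}
\Big|\sum_{x\in Z}g_{2s_0}(x,\alpha)\Big|\leq\sqrt{\E(Z)\,g_{2s_0}(\alpha,\alpha)}\ll\Delta(Z).
\end{equation}
Together with the lower bound in \eqref{eq:smooth}, this proves (a).

Now take $\alpha=c$. Each term in the sum in \eqref{eq:cs} is $O(R\log2D)$, so the bound survives the removal of $x_c$. Put
\[t(x)=(\ell(x,c)-2s_0+2R)^+.\]
By \eqref{eq:smooth}, part (b) will follow from
\begin{equation}\label{eq:tails}
\sum_{x\in \Omega\setminus\{x_c\}}t(x)\ll(\log2D)\sqrt{R\,\E(\Omega)}.
\end{equation}

For distinct $x,y\in \Omega$, put $a(x,y)=(\ell(x,y)-s_0)^+$ and $\tau(x,y)=\min\{t(x),t(y)\}$. Both are finite. We claim that
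\begin{equation}\label{eq:square}
a(f(x),f(y))^2\geq a(x,y)^2+\tau(x,y)^2-2A_0R\,a(x,y).
\end{equation}
If $\tau(x,y)=0$, this follows from $a(f(x),f(y))\geq(a(x,y)-A_0R)^+$, a consequence of \eqref{eq:contract}. If $\tau(x,y)>0$, then
\[\min\{\ell(x,c),\ell(y,c)\}=2s_0-2R+\tau(x,y).\]
Since $s_0\geq(A_0+3)R$, the triangle inequality gives $\ell(x,y)\geq s_0$, and \eqref{eq:contract} gives $\ell(f(x),f(y))\geq\ell(x,y)+\tau(x,y)$. So $a(f(x),f(y))\geq a(x,y)+\tau(x,y)$, and \eqref{eq:square} holds again.

The map $f$ permutes the ordered pairs of distinct points of $\Omega$. When we sum \eqref{eq:square} over these pairs, the terms in $a^2$ therefore cancel. With \eqref{eq:energy}, we are left with
\[\sum_{x\neq y}\tau(x,y)^2\leq2A_0R\sum_{x\neq y}a(x,y)\leq2A_0R\,\E(\Omega).\]
List the values of $t$ on $\Omega$ as $t_1\geq t_2\geq\cdots\geq t_D$, with $t_1=t(x_c)$. At least $k(k-1)$ ordered pairs have $\tau\geq t_k$. Hence $t_k\ll k^{-1}\sqrt{R\,\E(\Omega)}$ for $k\geq2$, and summing over $k$ proves \eqref{eq:tails}.
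\end{proof}

\section{Multipliers and heights on $\M_d$}\label{sec:global}

Now let $K$ be a number field and $f\in K(z)$. We apply Section~\ref{sec:local} over each $\CC_v$, and mark the resulting quantities with the subscript $v$. For distinct $x,y\in\PP^1(K)$, we have \cite[\S10.2]{br}
\begin{equation}\label{eq:sumg}
\sum_{v\in M_K}w_vg_v(x,y)=\hat h_f(x)+\hat h_f(y),
\end{equation}
with only finitely many non-zero terms. None of the sums below changes when $K$ is enlarged.

We first verify \eqref{eq:Lambda}. Choose a cycle with non-zero multiplier, and enlarge $K$ to contain it and the critical points. By \eqref{eq:formula}, we have $L_v=0$ for almost all $v$. Summing \eqref{eq:formula} over all places, and using \eqref{eq:sumg} and the product formula, we get $\sum w_vL_v=\hcrit(f)$. The lower bounds in Lemma~\ref{lem:formula} give the rest of \eqref{eq:Lambda}, and also show that $\Lambda(f)\geq\frac12\log d>0$.

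Put $\mathcal R=\sum w_vR_v$. By \eqref{eq:R} and the product formula, $\mathcal R=2d\,h(F)+\log(2(2d)!)$, where $h(F)$ is the projective height of the coefficients of $f$.

\begin{lemma}\label{lem:sum}
Let $\Omega$ be a finite union of cycles with $D=\#\Omega\geq1$, and let $Z\subseteq \Omega$. If $\Omega$ and $Z$ are stable under $\Gal(\overline K/K)$, then
\[\sum_{v\in M_K}w_v\Delta_v(Z)\ll\mathcal R\sqrt D\,(\log2D)^{3/2},\]
with an implied constant depending only on $d$.
\end{lemma}

\begin{proof}
By Galois stability, $\E_v(\Omega)$ and $\E_v(Z)$ do not depend on the $K$-embedding $\overline K\to\CC_v$. So we may assume that $\Omega\subseteq\PP^1(K)$. Periodic points have canonical height zero, and \eqref{eq:sumg} gives
\[\sum_vw_v\E_v(Z)=\sum_vw_v\E_v(\Omega)=A_2\mathcal RD\log2D.\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:uniform}]
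Multipliers and Lyapunov exponents are invariant under conjugation. By a lemma of Silverman \cite[p.~103]{barbados}, every conjugacy class has a representative with $h(F)\ll h_{\M_d}(f)$. So we may assume that $\mathcal R\ll h_{\M_d}(f)$. Note that then $\Lambda(f)\ll h_{\M_d}(f)$, since $L_v\leq A_0R_v$. Enlarge $K$ to contain the critical points and the cycles in question.

For a single cycle $X$, take $\Omega=Z=X$. By \eqref{eq:formula} and Lemma~\ref{lem:key}(a), we have $\log|\lambda|_v\leq nL_v+O(\Delta_v(X))$. Lemma~\ref{lem:sum} then gives
\begin{equation}\label{eq:positivepart}
\sum_{v\in M_K}w_v\Big(\frac1n\log|\lambda|_v-L_v\Big)^+\ll\mathcal R\,\frac{(\log2n)^{3/2}}{\sqrt n},
\end{equation}
which implies \eqref{eq:upper}.

For distinct cycles $X_1,\dots,X_m$, let $\Omega$ be their union, and fix a place $v$. At most $2d-2$ of the cycles contain one of the points $x_c$ of Lemma~\ref{lem:key}(b). For every other cycle, that lemma and \eqref{eq:formula} give $\log|\lambda_i|_v=n_iL_v+O(\Delta_v(X_i))$. Using $\log^+|\lambda_i|_v\geq0$ for the exceptional cycles, we obtain
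\[\sum_{i=1}^m\frac{\log^+|\lambda_i|_v}{n_i}\geq\big(m-(2d-2)\big)L_v^+-O\Big(\sum_{i=1}^m\frac{\Delta_v(X_i)}{n_i}\Big).\]
The exceptional cycles vary with $v$, but this inequality holds at every place. Summing it with the weights $w_v$ and applying Lemma~\ref{lem:sum} gives \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moduli}]
The upper bound follows from \eqref{eq:upper} and $\Lambda(f)\ll h_{\M_d}(f)$. For the lower bound, take $m=2d-1$ in \eqref{eq:lower}, so that $D\leq(2d-1)n^{3/2}$. By \eqref{eq:Lambda} and \eqref{eq:ingram},
\[\sum_{i=1}^{2d-1}\frac{h(\lambda_i)}{n_i}\geq\Big(c_1-O\big(n^{-1/4}(\log2n)^{3/2}\big)\Big)h_{\M_d}(f)-c_2.\]
Choose $n_0$ so that the coefficient is at least $c_1/2$ for all $n\geq n_0$.
\end{proof}

\section{Conjugates of a cycle}\label{sec:galois}

The group $\Gal(\overline K/K)$ permutes the cycles of $f\in K(z)$. The goal of this section is the following statement.

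\begin{lemma}\label{lem:galois}
If $f$ is not PCF, then for each $M$ only finitely many cycles of $f$ have at most $M$ conjugates over $K$.
\end{lemma}

The points of such a cycle generate an abelian extension of a field of degree at most $M$ over $K$. If that field were fixed, the lemma would follow from a theorem of Ferraguti and Pagano \cite[Theorem~5.1]{fp}. Since it may vary, we give a complete proof. The strategy of turning a Frobenius or inertia element into an invariant curve by equidistribution comes from Ji, Song and Xie \cite{jsx} and from \cite{fp}; see also \cite{zhang} for the division into tame and wild cases.

Let $c$ be a critical point with infinite orbit. Choose a place $v$ of $K$ above a prime $p>d$, and an embedding $\overline K\to\CC_v$ over $K$, such that $f$ has good reduction and $f(c),\dots,f^5(c)$ have distinct reductions. We denote reduction by a tilde. Let $k$ be the residue field of $\CC_v$, and let $q_0$ be the cardinality of the residue field of $K_v$. Since $p>d$, every iterate of $\tilde f$ is separable and tamely ramified.

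\begin{lemma}\label{lem:noform}
Let $N\geq5$ and $\varphi=\tilde f^N$. There are no $a\in k(z)^*$ and $s\geq1$ with $a\circ\varphi=(\varphi')^sa$.
\end{lemma}

\begin{proof}
Otherwise $\eta=(dz)^s/a$ satisfies $\varphi^*\eta=\eta$. For $P\in\PP^1(k)$, put $b(P)=1+\ord_P(\eta)/s$. Then $b(P)=1$ for almost all $P$, and
\[\sum_P(1-b(P))=2.\]
By tameness, $b(P)=e_Pb(\varphi(P))$, where $e_P$ is the ramification index of $\varphi$ at $P$.

If $P$ has infinite backward orbit, then $b=1$ at some iterated preimage of $P$, and so $0<b(P)\leq1$. If $P$ has finite backward orbit, then $P$ is periodic and totally ramified, and so $b(P)=0$. Thus $0\leq b\leq1$ everywhere, and $b\leq\frac12$ at each critical value of $\varphi$. But $\tilde f(\tilde c),\dots,\tilde f^5(\tilde c)$ are five distinct critical values of $\varphi$. The sum above is therefore at least $\frac52$, a contradiction.
\end{proof}

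\begin{lemma}\label{lem:frobenius}
For each $M$ there is a $\rho<1$ with the following property. If the cycle $X$ has at most $M$ conjugates over $K$, then there are $j\geq0$ and $q\in\{1,q_0,\dots,q_0^M\}$ such that
\[[f^j(x),x^q]_v\leq\rho\quad\text{for all }x\in X,\]
and such that $f^j$ fixes no point of $X$ if $q=1$.
\end{lemma}

\begin{proof}
Let $E$ be the fixed field of the stabilizer of $X$ in $\Gal(\overline{K_v}/K_v)$, so that $[E:K_v]\leq M$. Let $q_E$ be the cardinality of its residue field. Let $E'=E(X)$, with valuation ring $\mathcal O$ and uniformizer $\varpi$. The group $\Gal(E'/E)$ acts faithfully on $X$ and commutes with $f$. So each of its elements acts as an iterate of $f$, and the group is cyclic.

Write the ramification index of $E'/E$ as $e_0p^t$, with $p\nmid e_0$. Frobenius acts on tame inertia by the $q_E$-th power map, and the extension is abelian, so $e_0$ divides $q_E-1$. Hence $|\varpi|^{p^t}\leq\rho_0$, for some $\rho_0<1$ depending only on $v$ and $M$. We take $\rho=\max\{|p|,\rho_0^{1/p}\}$. Below we use that $x$ or $1/x$ lies in $\mathcal O$ for each $x\in X$.

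If $t=0$, choose $\sigma\in\Gal(E'/E)$ inducing the $q_E$-th power map on the residue field. Then $[\sigma(x),x^{q_E}]_v\leq|\varpi|\leq\rho$ for all $x\in X$, and we take $q=q_E$.

If $t\geq1$, let $\sigma$ generate the wild inertia group, and put $\tau=\sigma^{p^{t-1}}\neq1$. We have $(\sigma-1)\varpi^i\mathcal O\subseteq\varpi^{i+1}\mathcal O$ for all $i\geq0$. Also $\tau-1\equiv(\sigma-1)^{p^{t-1}}$ modulo $p$ in $\ZZ[\sigma]$. Therefore
\[(\tau-1)\mathcal O\subseteq p\mathcal O+\varpi^{p^{t-1}}\mathcal O,\]
and $[\tau(x),x]_v\leq\rho$ for all $x\in X$. As $\tau$ acts on $X$ by a non-trivial rotation, we may take $q=1$.
\end{proof}

We will use Yuan's equidistribution theorem \cite{yuan}, with Chambert-Loir's description of the limit measure \cite{cl}, in the following form. Let $f$ act coordinatewise on $(\PP^1)^r$, and consider a sequence of periodic points with only finitely many terms in any proper Zariski closed subset. Then, at a place of good reduction, the Galois orbits of these points equidistribute to the Dirac mass at the Gauss point of the Berkovich space of $(\PP^1)^r$.

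\begin{proof}[Proof of Lemma~\ref{lem:galois}]
Suppose that infinitely many cycles have at most $M$ conjugates. Keep infinitely many for which Lemma~\ref{lem:frobenius} gives the same $q$, and write $j_X$ for the integer that it attaches to $X$. Let $Z\subseteq\PP^1\times\PP^1$ be the set of all points $(x,f^{j_X}(x))$, where $X$ is one of these cycles and $x\in X$. Then $Z$ is infinite, both projections are injective on $Z$, and $\Phi=(f,f)$ satisfies $\Phi(Z)=Z$.

The function $(x,y)\mapsto[y,x^q]_v$ extends continuously to the Berkovich space of $\PP^1\times\PP^1$, and equals $1$ at the Gauss point. Let $T$ be the closed set on which it is at most $\rho$. For any finite extension $K'/K$ and any point $(x,f^{j_X}(x))\in Z$, a proportion at least $1/M$ of its $K'$-conjugates have first coordinate in $X$. These conjugates lie in $T$.

If $Z$ were Zariski dense, it would contain a sequence to which equidistribution applies, and this contradicts the previous paragraph. So the Zariski closure of $Z$ has dimension one, and $\Phi$ permutes its one-dimensional components. Let $W$ be such a component over $\overline K$, and choose $N\geq5$ with $\Phi^N(W)=W$. Since $W\cap Z$ is infinite, the coordinates $x$ and $y$ are non-constant on $W$. If $q=1$, then $W$ is not the diagonal.

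Let $K'/K$ be a finite extension over which $W$ is defined. Apply equidistribution on $\PP^1$, over $K'$, to the first coordinates of the points of $W\cap Z$. The first projection of $W^{\mathrm{an}}\cap T$ is compact and contains a proportion at least $1/M$ of each of these Galois orbits, so it contains the Gauss point. In other words, the Gauss norm on $\CC_v(x)$ has an extension $\zeta$ to $\CC_v(W)$ with $|y-x^q|_\zeta<1$. There are finitely many such extensions. The map $\Phi^N$ sends this finite set into itself, because $f$ has good reduction and $\tilde f(z^q)=\tilde f(z)^q$. After replacing $N$ by a multiple, we may assume that $\Phi^N$ fixes one such $\zeta$.

Let $\mathcal K$ be the residue field of $\zeta$, a finite extension of $k(\tilde x)$ in which $\tilde y=\tilde x^q$. Pullback by $\Phi^N$ induces a $k$-embedding $\iota:\mathcal K\to\mathcal K$ with $\iota(\tilde x)=\varphi(\tilde x)$, where $\varphi=\tilde f^N$. Define a non-zero function on $W$ by $\xi=y-x$ if $q=1$, and by $\xi=dy/dx$ if $q>1$. In the two cases we have, respectively,
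\[\frac{\xi\circ\Phi^N}{\xi}=\frac{f^N(y)-f^N(x)}{y-x}\quad\text{and}\quad\frac{\xi\circ\Phi^N}{\xi}=\frac{(f^N)'(y)}{(f^N)'(x)}.\]
The residue of this quotient is $\gamma=\varphi'(\tilde x)$ in the first case, and $\gamma=\varphi'(\tilde x)^{q-1}$ in the second. The group $|\CC_v^*|$ is divisible, so it is also the value group of $\zeta$. We may thus multiply $\xi$ by a constant to arrange that $|\xi|_\zeta=1$. Then $\tilde\xi\neq0$ and $\iota(\tilde\xi)=\gamma\tilde\xi$.

Let $\tilde\xi^r+a_1\tilde\xi^{r-1}+\cdots+a_r=0$ be the minimal equation of $\tilde\xi$ over $k(\tilde x)$, so that $a_r\neq0$. Applying $\iota$ and dividing by $\gamma^r$ gives another monic equation of degree $r$ for $\tilde\xi$ over $k(\tilde x)$. The two must coincide, and so $a_r\circ\varphi=\gamma^ra_r$. This contradicts Lemma~\ref{lem:noform}.
\end{proof}

\section{Long cycles of a fixed map}\label{sec:fixed}

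In this section $f\in K(z)$ is fixed, and implied constants may depend on $f$, $K$ and $v$. Let $X$ be a cycle of period $n$ with $m$ conjugates over $K$, let $\Omega$ be their union, and let $D=\#\Omega=mn$. All limits are taken as $n\to\infty$. We write
\[G_v(\beta)=\frac1D\sum_{x\in \Omega}g_v(x,\beta).\]

\begin{proof}[Proof of Theorem~\ref{th:log}]
The sets $\Omega$ equidistribute to $\mu_v$ \cite{br,frl}, and $u_v$ is continuous. By \eqref{eq:green}, the first assertion is therefore equivalent to $G_v(\alpha)\to0$.

Let $c=f^k(\alpha)$ be critical. Keeping the sets $\Omega$ as they are, enlarge $K$ to contain $c$ and the points of $f^{-k}(c)$, and extend $v$ by means of the chosen embedding. Each $\Omega$ is still Galois stable, so Lemma~\ref{lem:sum} gives
\begin{equation}\label{eq:small}
\sum_{v'\in M_K}w_{v'}\Delta_{v'}(\Omega)=o(D).
\end{equation}
In particular $\Delta_v(\Omega)=o(D)$, and Lemma~\ref{lem:key}(a) gives
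\begin{equation}\label{eq:liminf}
G_v(\beta)\geq-o(1)\quad\text{for every }\beta.
\end{equation}

We claim that $G_v(c)\to0$. Suppose first that $c$ is preperiodic. For large $n$ we have $c\notin \Omega$, and so $\sum_{v'}w_{v'}G_{v'}(c)=0$ by \eqref{eq:sumg}. By Lemma~\ref{lem:key}(a) and \eqref{eq:small}, the terms with $v'\neq v$ add up to at least $-o(1)$. Hence $G_v(c)\leq o(1)$, which proves the claim in this case.

Suppose instead that $c$ is not preperiodic. Then $m\to\infty$, by Lemma~\ref{lem:galois}. The orbit of $c$ in $\PP^1(\CC_v)$ converges to at most one cycle. So for large $n$, Lemma~\ref{lem:contract} shows that the point $x_c\in \Omega$ nearest to $c$ satisfies $\ell_v(x_c,c)\leq(A_0+1)R_vn$. By Lemma~\ref{lem:key}(b),
\[G_v(c)=\frac{g_v(x_c,c)}{D}+O\Big(\frac{\Delta_v(\Omega)}{D}\Big)=O\Big(\frac1m\Big)+o(1),\]
and the claim follows again.

Since $f$ permutes $\Omega$, the second identity in \eqref{eq:green} gives
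\[G_v(c)=\sum_{f^k(\beta)=c}G_v(\beta).\]
The left side tends to $0$, so by \eqref{eq:liminf} each term on the right does too. In particular $G_v(\alpha)\to0$.

For the last assertion we may assume that $\alpha\in\PP^1(K)$, and that $S$ contains every place with $R_v>0$. If $X$ consists of points that are $S$-integral relative to $\alpha$, then $G_v(\alpha)=0$ for all $v\notin S$. By \eqref{eq:sumg},
\[\hat h_f(\alpha)=\sum_{v\in S}w_vG_v(\alpha).\]
If there were infinitely many such cycles, their periods would tend to infinity, and we would get $\hat h_f(\alpha)=0$. This is impossible when $\alpha$ is not preperiodic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For large $n$ we have $\lambda\neq0$. The multipliers of the $m$ conjugates of $X$ are the conjugates of $\lambda$, each occurring equally often. Put
\[\delta_\sigma=\frac1n\log|\sigma(\lambda)|_v-L_v.\]
By \eqref{eq:formula}, the average of $\delta_\sigma$ over $\sigma$ is $-\sum_cG_v(c)$, and we have just shown that this tends to $0$. Now apply \eqref{eq:positivepart} over a number field containing $X$ and the critical points, and keep only the places above $v$. This shows that the average of $\delta_\sigma^+$ tends to $0$ as well. Since $|\delta_\sigma|=2\delta_\sigma^+-\delta_\sigma$, we obtain \eqref{eq:mainlocal}.

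Applying \eqref{eq:mainlocal} at the finitely many places with $L_v>0$ gives $\liminf h(\lambda)/n\geq\Lambda(f)$. Together with \eqref{eq:upper}, this proves \eqref{eq:mainheight}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:common}]
Let $\lambda$ run through infinitely many common multipliers, belonging to cycles of periods $n_1$ for $f_1$ and $n_2$ for $f_2$. Both periods tend to infinity. Since $\Lambda(f_1)$ and $\Lambda(f_2)$ are positive, \eqref{eq:mainheight} shows that $n_2/n_1$ tends to $\theta=\Lambda(f_1)/\Lambda(f_2)$. Then \eqref{eq:mainlocal} gives $L_v(f_1)=\theta L_v(f_2)$ for every $v$.

Under the further hypothesis we may take $n_1=n_2$, and so $\theta=1$. Part (a) follows from \eqref{eq:Lambda} and \eqref{eq:ingram}. For (b), we use \cite[Theorem~1.2]{jxz}. It states that if $f_1,f_2\in\overline\QQ[z]$ have the same degree and the same complex Lyapunov exponent, and the Julia set of $f_1$ is disconnected, then $f_1$ is intertwined with $f_2$ or with its complex conjugate. The equality of exponents is the case of $L_v(f_1)=L_v(f_2)$ in which $v$ is given by the inclusion $K\subseteq\CC$.
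\end{proof}

\end{document}
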